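\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,booktabs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\so}{\lie{so}}
\newcommand{\su}{\lie{su}}
\newcommand{\un}{\lie{u}}
\newcommand{\sP}{\lie{sp}}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\bF}{\mathbb F}
\newcommand{\curv}{\mathcal K}
\newcommand{\cyc}{\mathfrak S}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
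\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{Parallel torsion with arbitrary holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Metric connections with parallel torsion and irreducible holonomy were
  classified by Cleyton and Swann. We give a classification that assumes
  nothing about the holonomy or about the algebraic type of the torsion.
  Locally, every such geometry is a warped bundle with homogeneous fibre.
  The base is a product of Riemannian, K\"ahler, hyperK\"ahler,
  quaternionic K\"ahler, nearly K\"ahler and nearly parallel $G_2$
  manifolds and symmetric spaces of group type. The torsion tensor
  determines the fibre, the twisting and the warping, while the factors of
  the base may be chosen freely within their types. For complete, simply
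  connected manifolds there is a global decomposition in the manner of
  de~Rham. We also determine which of these metrics are Einstein.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theorems of de~Rham and Berger describe Riemannian holonomy in two
stages: a manifold splits into irreducible factors, and each factor is
symmetric or belongs to a short list of geometries. It is natural to look for
a similar description of metric connections whose torsion is parallel. Such
connections exist on all homogeneous Riemannian manifolds, and also on
Sasakian, $3$-Sasakian, nearly K\"ahler and nearly parallel $G_2$ manifolds.

The second stage was carried out by Cleyton and Swann~\cite[Theorem
5.14]{CS}. If the torsion is parallel and non-zero and the holonomy is
irreducible, then the manifold is locally homogeneous, nearly K\"ahler of
dimension six, or nearly parallel $G_2$, apart from a three-dimensional case
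that was added by Moroianu and Schwahn~\cite[Theorem 4.4]{MS}. The first
stage is the difficult one, because reducible holonomy no longer leads to a
product.

For skew-symmetric torsion, Cleyton, Moroianu and Semmelmann~\cite{CMS}
found a local submersion with naturally reductive fibres and translated the
problem into one about principal bundles with parallel curvature. They solved
that problem when the fibres are spanned by parallel vector fields. Further
classifications are known when the stabiliser of the three-form is
irreducible or almost irreducible~\cite{MS}, when the three-form is
closed~\cite{MS2}, when the holonomy lies in $G_2$~\cite{MSem}, and for nearly
K\"ahler manifolds~\cite{Nagy}. Beyond skew-symmetric torsion, Moroianu and
Pilca~\cite{MP} treated the sum of a three-form and a non-zero vectorial part.
Recently Ni~\cite{Ni} classified the complex-irreducible holonomies of
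Hermitian connections with parallel torsion, and gave a local normal form for
metrics with parallel Chern torsion.

In this article we treat the general case. We show that a manifold with
parallel torsion is locally, and globally if it is complete and simply
connected, of the form
\begin{equation}\label{eq:intro}
  M=(S_1\times\dots\times S_k\times L/K)/A .
\end{equation}
Here $L/K$ is a reductive homogeneous space. Each $S_i$, called a block, is
locally a principal bundle over a manifold $N_i$ carrying one of the classical
geometries in Table~\ref{tab}. Its group $A_i$ is $Sp(1)$ or $\bR^r$ with
$0\leqslant r\leqslant3$, and $A=\prod A_i$. The metrics of the $N_i$ are
warped by characters of $L$. All the algebraic ingredients are determined by
the value of the torsion at one point. The blocks are unique and are
otherwise unconstrained. The algebraic ingredients are characterised by a few
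explicit identities. One cannot expect to list them, since they include every
Lie algebra with an inner product.

Several ideas come from the papers above. The use of Berger algebras is due
to~\cite{CS}, the Lie algebra of $L$ appears for skew torsion in~\cite{CMS},
and working with the stabiliser of the torsion in place of the holonomy was
proposed in~\cite{MS}. Warping by characters occurs in~\cite{MP,Ni}, and the
latter also contains extensions of hyperK\"ahler manifolds by their
holomorphic symplectic forms. The new step is to solve the Bianchi identities
in general. After an explicit change of connection they produce mutually
commuting families of vector fields on the frame bundle, and these can be
integrated globally.

Section~\ref{sec:frames} sets up the structure equations, and
section~\ref{sec:berger} finds the Berger algebra of the stabiliser of a
torsion tensor. The geometries~\eqref{eq:intro} are constructed in
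section~\ref{sec:construction}. In section~\ref{sec:class} we prove that there
are no others: Theorem~\ref{thm:local} is the local classification and
Theorem~\ref{thm:global} the global one. In the last section,
Theorem~\ref{thm:skew} specialises the result to skew-symmetric torsion, which
settles the classification problem of~\cite{CMS}, and
Theorem~\ref{thm:einstein} identifies the Einstein metrics.

\section{Metric Connections and Frame Bundles}\label{sec:frames}

By a \emph{geometry} we mean a connected Riemannian manifold $(M,g)$ with a
metric connection $\nabla$. Our conventions for torsion and curvature are
$T(X,Y)=\nabla_XY-\nabla_YX-[X,Y]$ and
$R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. The symbol $\cyc$ denotes a cyclic
sum. For a skew bilinear map $b$ and a vector-valued one-form $\theta$, we
write $\frac12b(\theta,\theta)$ for the two-form
$(v,w)\mapsto b(\theta v,\theta w)$.

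\begin{definition}
  Let $V$ be a Euclidean vector space and $T\in\Lambda^2V^*\otimes V$. A
  geometry \emph{has parallel torsion $T$} if its torsion is parallel and
  equals $T$ in some orthonormal frame $V\to T_xM$. Such frames are called
  \emph{adapted}. The geometry is \emph{Ambrose--Singer} if its curvature is
  parallel as well.
\end{definition}

Ambrose--Singer geometries are locally homogeneous~\cite{AS}. We shall produce
geometries by means of the following standard observation.

\begin{lemma}\label{lem:descent}
  Let $\lie h\leqslant\so(V)$ annihilate $T$. Suppose a manifold $E$ carries a
  pointwise surjective $V$-valued one-form $\theta$ and an $\lie h$-valued
  one-form $\omega$ such that
  \begin{equation}\label{eq:first}
    d\theta+\omega\wedge\theta=\tfrac12T(\theta,\theta).
  \end{equation}
  Then $\ker\theta$ is integrable. If $E\to M$ is a surjective submersion
  whose fibres are the leaves, then $M$ has a unique geometry for which
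  $\theta$ and $\omega$ are the pull-backs of the solder and connection forms
  under a bundle map from $E$ to the orthonormal frame bundle. It has parallel
  torsion~$T$.
\end{lemma}

\begin{proof}
  Integrability is clear from~\eqref{eq:first}. Through $\theta$, each point
  of $E$ defines a frame on $M$. For $v$ tangent to the leaves we have
  $\mathcal L_v\theta=-\omega(v)\theta$, so along a fibre these frames differ
  by elements of the connected group of $\lie h$. Hence the inner product and
  the tensor $T$ descend to $M$. Take the metric connection with this torsion.
  The pull-back of its connection form also satisfies~\eqref{eq:first}, so it
  equals $\omega$ by Cartan's lemma. Since $\omega$ annihilates $T$, the
  torsion is parallel.
\end{proof}

Now let $M$ be simply connected with parallel torsion $T$. Let $H$ be the
identity component of the stabiliser of $T$ in $O(V)$, and let $\lie h$ be its
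Lie algebra. A connected component $B$ of the set of adapted frames is a
principal $H$-bundle, and $\nabla$ is given by a connection form $\omega$ on
$B$. If $\beta\colon V\to\lie h$ is an equivariant linear map, then
$\omega+\beta\theta$ is another connection on $B$. Its torsion is the constant
tensor $T+\delta\beta$, where $(\delta\beta)(X,Y)=\beta(X)Y-\beta(Y)X$. Its
curvature differs from that of $\omega$ by the constant tensor
$[\beta X,\beta Y]+\beta T(X,Y)$.

Let $\omega^\circ$ be any connection on $B$ with constant torsion $T^\circ$,
and let $R^\circ$ be its curvature. Then $\kappa=\omega^\circ+\theta$ is a
parallelism with values in $\lie e=\lie h\oplus V$. For $x\in\lie e$ let
$\hat x$ be the vector field with $\kappa(\hat x)=x$. At $u\in B$ put
$[x,y]_u=\kappa_u([\hat x,\hat y])=-d\kappa_u(\hat x,\hat y)$. For
$\xi,\xi'\in\lie h$ and $X,Y\in V$ we have
\[
  [\xi,\xi']_u=[\xi,\xi'],\quad [\xi,X]_u=\xi X,\quad
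  [X,Y]_u=-T^\circ(X,Y)-R^\circ_u(X,Y).
\]
Write $\curv(\lie h)$ for the space of maps $C\colon\Lambda^2V\to\lie h$ with
$\cyc\,C(X,Y)Z=0$. Its elements are symmetric operators on
$\Lambda^2V\cong\so(V)$. We extend them to $\Lambda^2\lie e$ by zero.

\begin{lemma}\label{lem:bianchi}
  We have $[x,y]_u=b(x,y)-C_u(x,y)$, where $C_u\in\curv(\lie h)$ and $b$ is an
  $H$-equivariant map that depends only on $\lie h$ and $T^\circ$. Moreover,
  \begin{equation}\label{eq:jacobi}
    \cyc\,[[x,y]_u,z]_u=-\cyc\,(\hat zC)_u(x,y).
  \end{equation}
\end{lemma}

\begin{proof}
  The first Bianchi identity reads
  $\cyc\,R^\circ_u(X,Y)Z=\cyc\,T^\circ(T^\circ(X,Y),Z)$. Its solutions in
  $\Lambda^2V^*\otimes\lie h$ form an $H$-invariant affine space modelled on
  $\curv(\lie h)$. The solution of least norm is $H$-invariant and
  defines~$b$. Equation~\eqref{eq:jacobi} is the Jacobi identity for
  $\hat x,\hat y,\hat z$.
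\end{proof}

\section{Berger Algebras of Stabilisers}\label{sec:berger}

\subsection{Facts and Definitions}

The \emph{Berger algebra} $\lie b$ of $\lie h\leqslant\so(V)$ is the span of
the values of the elements of $\curv(\lie h)$. It is an ideal of $\lie h$.
Decompose $V$ orthogonally as
\begin{equation}\label{eq:V}
  V=\lie m\oplus W_1\oplus\dots\oplus W_k,
\end{equation}
where $\lie m$ is the kernel of $\lie b$ and the $W_i$ are non-trivial
irreducible $\lie b$-modules. Let $C\in\curv(\lie h)$. By symmetry, $C(X,Y)=0$
if $X\in\lie m$ or if $X,Y$ lie in different summands. The Bianchi identity
then gives $C(X,Y)Z=0$ for $X,Y\in W_i$ and $Z\perp W_i$. Thus, as
in~\cite[section 4]{CS},
\begin{equation}\label{eq:K}
  \lie b=\bigoplus\lie g_i,\qquad \curv(\lie h)=\bigoplus\curv(\lie g_i),
\end{equation}
where $\lie g_i=\lie b\cap\so(W_i)$ acts irreducibly on $W_i$ and is its own
Berger algebra.

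We use the theorem of Berger and Simons~\cite{Berger,Simons} in its algebraic
form; see also~\cite[Chapter 10]{Besse}. An irreducible
$\lie g\leqslant\so(W)$ is its own Berger algebra exactly when it is the
isotropy algebra of an irreducible symmetric space or one of $\so(n)$,
$\un(m)$, $\su(m)$, $\sP(m)$, $\sP(m)\oplus\sP(1)$, $\lie g_2$,
$\lie{spin}(7)$ in its standard representation. If $\lie g$ is not in the
latter list, then $\curv(\lie g)$ is one-dimensional. For $\su(m)$, $\sP(m)$
and $\lie g_2$, the elements of $\curv(\lie g)$ are Ricci-flat.

For irreducible $W$, the algebra $\bF=\End_{\lie g}(W)$ is $\bR$, $\bC$ or
$\bH$, and conjugation in $\bF$ is transposition. Define
$\Omega\colon\Lambda^2W\to\im\bF$ by $\ip{\Omega(X,Y)}q=\ip{qX}Y$ for
$q\in\im\bF$. The invariant two-forms on $W$ are exactly the components of
$\Omega$. For $a\in\bF$ we have $\Omega(aX,aY)=a\,\Omega(X,Y)\,\bar a$, and so
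\begin{equation}\label{eq:Omega}
  \Omega(aX,Y)+\Omega(X,aY)=a\,\Omega(X,Y)+\Omega(X,Y)\,\bar a.
\end{equation}

The next lemma is essentially~\cite[Lemma 5.13]{CS}. We include a proof, in
which the Casimir argument goes back to Kostant~\cite{Kostant}.

\begin{lemma}\label{lem:inv}
  Let $\lie g\leqslant\so(W)$ be non-zero, irreducible and equal to its Berger
  algebra. If $\Lambda^2W^*\otimes W$ has a non-zero invariant, then either
  $\lie g$ is simple and $W\cong\lie g$, or $(\lie g,W)$ is $(\su(3),\bC^3)$
  or $(\lie g_2,\bR^7)$. The invariants are three-forms. They are,
  respectively, the multiples of the Lie bracket, the real parts of the
  complex volume forms, and the multiples of the $G_2$ form.
\end{lemma}

\begin{proof}
  The invariants correspond to equivariant maps
  $W\to\so(W)=\lie g\oplus\lie g^\perp$. If $W$ occurs in $\lie g$, then it is
  a simple ideal, and it is all of $\lie g$ by faithfulness.

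  In the symmetric case, the compact form has curvature
  $\pm\sum_a\ip{\xi_aX}Y\xi_a$, where $\xi_a$ is an orthonormal basis for some
  invariant inner product on $\lie g$. The Casimir operator $-\sum\xi_a^2$ is
  a scalar $s>0$ on $W$. On $\Lambda^2W$ it sends $X\wedge Y$ to
  $2s\,X\wedge Y-2\sum\xi_aX\wedge\xi_aY$. By the Bianchi identity, the last
  sum is a multiple of the curvature evaluated on $X\wedge Y$. So the Casimir
  operator is $2s$ on $\lie g^\perp$, and $W$ does not occur there.

  For $\so(n)$ we have $\lie g^\perp=0$. Invariance under the centre of the
  group excludes all the remaining cases except $\su(3)$ and $\lie g_2$. For
  these, $\lie g^\perp$ is $\bR\oplus W$ and $W$, respectively.
\end{proof}

\subsection{Stabilisers}

Let $\lie h$ be the stabiliser of an arbitrary $T\in\Lambda^2V^*\otimes V$, and
let $\lie k$ be the complement of $\lie b$ in $\lie h$ with respect to the
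trace form. The algebra $\lie g_i$ has no invariant vector in $W_i$ and is
trivial on the other summands of~\eqref{eq:V}. So $W_i$ cannot occur exactly
once in a non-zero component of $T$. The components that involve $W_i$ are
therefore
\begin{equation}\label{eq:components}
  T_i\colon\Lambda^2W_i\to W_i,\qquad \lie m\otimes W_i\to W_i,\qquad
  \Lambda^2W_i\to\lie m .
\end{equation}
The second is given by a linear map $\lie m\to\bF_i$, and the third factors
through~$\Omega_i$.

\begin{proposition}\label{prop:types}
  Each $(\lie g_i,W_i)$ appears in Table~\ref{tab}. We have $T_i\neq0$ for
  $\su(3)$ and $\lie g_2$, and $T_i=0$ for the orthogonal, unitary and
  symplectic types. The algebra $\lie k$ preserves~\eqref{eq:V} and acts on
  $W_i$ through $\im\bF_i$. This action is trivial unless $\bF_i=\bH$.
\end{proposition}

\begin{proof}
  If $T_i\ne0$, apply Lemma~\ref{lem:inv}. If $T_i=0$, the
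  components~\eqref{eq:components} are preserved by the centraliser of $\bF_i$
  in $\so(W_i)$, which is $\so(n)$, $\un(m)$ or $\sP(m)$. This centraliser
  lies in $\lie h$ and is its own Berger algebra, so it equals $\lie g_i$. We
  count $\so(2)$ as unitary and $\so(3)$ as adjoint.

  Since $\lie k$ commutes with $\lie b$, it preserves $W_i=\lie g_iV$ and acts
  there through $\im\bF_i$. In the unitary type, $\lie k$ is orthogonal to the
  complex structure $J_i\in\lie g_i$. For $\su(3)$, the complex structure does
  not preserve~$T_i$.
\end{proof}

\begin{table}[tp]
  \centering\small
  \begin{tabular}{@{}lccclc@{}}
    \toprule
    Type&$\lie g$&$W$&$\bF$&Base $N$ of a block&$\dim\lie a$\\
    \midrule
    orthogonal&$\so(n)$, $n\geqslant4$&$\bR^n$&$\bR$&Riemannian&$0$\\
    adjoint&$\so(3)$&$\lie g$&$\bR$&Riemannian&$0$\\
    &other simple&$\lie g$&$\bR$&flat, $(G\times G)/G$, $G^{\bC}/G$&$0$\\
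    unitary&$\un(m)$&$\bC^m$&$\bC$&K\"ahler&$0,1$\\
    symplectic&$\sP(m)$&$\bH^m$&$\bH$&hyperK\"ahler ($c=0$)&$0,1,2,3$\\
    &&&&quaternionic K\"ahler ($c\ne0$)&$3$\\
    weak&$\su(3)$&$\bC^3$&$\bC$&strictly nearly K\"ahler&$0$\\
    &$\lie g_2$&$\bR^7$&$\bR$&nearly parallel $G_2$&$0$\\
    \bottomrule
  \end{tabular}
  \medskip
  \caption{The summands of the Berger algebra of a stabiliser. The last two
    columns are explained in section~\ref{sec:construction}. The compact
    connected subgroup of $SO(W)$ with Lie algebra $\lie g$ is denoted by $G$.}
  \label{tab}
\end{table}

\section{Blocks and Associated Geometries}\label{sec:construction}

\subsection{Algebraic Data}

\begin{definition}\label{def:datum}
  A \emph{datum} $D$ consists of the following.
  \begin{enumerate}[\upshape (i)]
  \item A Lie algebra with a reductive decomposition
    $\lie l=\lie k\oplus\lie m$ and a $\lie k$-invariant inner product
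    on~$\lie m$.
  \item Representations $(\lie g_i,W_i)$ from Table~\ref{tab}, for
    $i=1,\dots,k$, with invariant three-forms
    $\tau_i\colon\Lambda^2W_i\to W_i$ that are non-zero exactly for the weak
    type.
  \item Lie algebra homomorphisms $\rho_i\colon\lie l\to\bF_i$, linear maps
    $\partial_i\colon\im\bF_i\to\lie l$ and real numbers $c_i$, such that
    $\re\rho_i(\lie k)=0$ and
    \begin{gather}
      [x,\partial_iq]=\partial_i\bigl(\rho_i(x)q+q\,\overline{\rho_i(x)}\bigr),
      \label{eq:equiv}\\
      \rho_i\partial_iq=c_iq,\qquad \rho_j\partial_i=0\quad(j\ne i),
      \label{eq:cross}
    \end{gather}
    for $x\in\lie l$ and $q\in\im\bF_i$. Unless $\bF_i=\bH$, we require that
    $\rho_i$ is real-valued and $c_i=0$. For the weak type we require
    $\rho_i=0$ and $\partial_i=0$.
  \item A $\lie k$-invariant form $\mu_i\in\lie m^*$ for each unitary $i$, and
    an equivariant linear map $\phi_i\colon W_i\to\lie g_i$ for each adjoint
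    $i$. For the other indices we put $\mu_i=0$ and $\phi_i=0$.
  \end{enumerate}
\end{definition}

Given a datum, set $V=\lie m\oplus\bigoplus W_i$,
$\lie h=\lie k\oplus\bigoplus\lie g_i$ and $\lie e=\lie h\oplus V$. Define a
skew bracket on $\lie e$ as follows. The algebras $\lie l$ and $\lie g_i$ keep
their brackets. For $x\in\lie l$, $\xi\in\lie g_i$ and $X,Y\in W_i$, put
\begin{equation}\label{eq:bracket}
  [x,X]=\rho_i(x)X,\quad[\xi,X]=\xi X,\quad
  [X,Y]=\partial_i\Omega_i(X,Y)-\tau_i(X,Y).
\end{equation}
All other brackets are zero. The Jacobi identity need not hold. However, by
\eqref{eq:Omega} and \eqref{eq:equiv}, the Lie algebra
$\lie l\oplus\bigoplus\lie g_i$ acts on $\lie e$ by derivations. So the simply
connected group $L$ of $\lie l$ acts by automorphisms, which we denote by
$\Ad$. The subalgebra $\lie h$ acts skew-symmetrically on $V$ and annihilates
$T^\circ=-[\cdot,\cdot]_V$.

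Define an equivariant map $\beta\colon V\to\lie h$ by $\beta=\sum\mu_iJ_i$ on
$\lie m$ and $\beta=\phi_i$ on $W_i$. The \emph{torsion of $D$} is
$T=T^\circ+\delta\beta$. For $U,U'\in\lie m$ and $X,Y\in W_i$, its non-zero
components are
\begin{equation}\label{eq:torsion}
  \begin{aligned}
    T(U,U')&=-[U,U']_{\lie m},\\
    T(U,X)&=-\rho_i(U)X+\mu_i(U)J_iX,\\
    T(X,Y)&=\tau_i(X,Y)+2\phi_i(X)Y-(\partial_i\Omega_i(X,Y))_{\lie m}.
  \end{aligned}
\end{equation}

By \eqref{eq:equiv}, the image $\lie a_i$ of $\partial_i$ is an ideal of
$\lie l$. It is Abelian if $c_i=0$. If $c_i\ne0$, then $\rho_i$ maps it
isomorphically to $\sP(1)=\im\bH$, and applying $\rho_i$ to \eqref{eq:equiv}
shows that $\re\rho_i=0$. The subspaces
\[
  \lie p_i=\lie g_i\oplus W_i\oplus\lie a_i\subset\lie e
\]
are closed under the bracket. By \eqref{eq:equiv} and \eqref{eq:cross},
\begin{equation}\label{eq:commute}
  [\lie p_i,\lie p_j]=0\qquad(i\ne j).
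\end{equation}

\subsection{Blocks}

In this subsection we fix $i$ and omit it from the notation.

\begin{definition}
  A \emph{block} is a connected principal $G$-bundle $P\to S$ with a
  parallelism $\kappa=\omega+\theta+\eta\colon TP\to\lie g\oplus W\oplus\lie a$
  that reproduces the generators of the $G$-action and satisfies
  \begin{equation}\label{eq:block}
    d\kappa+\tfrac12[\kappa,\kappa]=\tfrac12R(\theta,\theta)
  \end{equation}
  for some function $R\colon P\to\Lambda^2W^*\otimes\lie g$. We usually refer
  to the block as $S$. It is \emph{complete} if the metric
  $|\theta|^2+|\eta|^2$ on $S$ is complete, for some inner product
  on~$\lie a$.
\end{definition}

The vector fields dual to $\eta$ give a locally free action of $\lie a$ on
$S$. We call a local space of orbits $N$ the \emph{base} of the block. Blocks
are familiar objects.

\begin{proposition}\label{prop:blocks}
  \begin{enumerate}[\upshape (a)]
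  \item If $\lie a=0$, a block is a manifold $S=N$ with a $G$-structure and a
    $G$-connection of torsion $\tau$. These are the geometries in
    Table~\ref{tab}. For the weak type the scale is fixed by~$\tau$.
  \item If $\lie a\neq0$ and $c=0$, a block is locally a principal
    $\bR^r$-bundle with connection over a K\"ahler or hyperK\"ahler manifold,
    whose curvature forms are $r=\dim\lie a$ of the K\"ahler forms.
  \item If $c\ne0$, a block is locally the Konishi bundle~\cite{Konishi} of a
    quaternionic K\"ahler manifold of scalar curvature $8m(m+2)c$.
  \end{enumerate}
  Every manifold of one of these kinds is locally the base of a block.
\end{proposition}

In dimension four, quaternionic K\"ahler means Einstein with vanishing Weyl
curvature on $\im\bH\subset\Lambda^2W$. Up to constant rescalings, the unitary
blocks with $\lie a\neq0$ are the Sasakian manifolds. The symplectic blocks
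with $\dim\lie a=3$ are likewise the $3$-$(\alpha,\delta)$-Sasakian manifolds
of Agricola and Dileo~\cite{AD}.

\begin{proof}
  The $W$- and $\lie a$-components of \eqref{eq:block} are
  \[
    d\theta+(\omega+\rho(\eta))\wedge\theta=\tfrac12\tau(\theta,\theta),\qquad
    d\eta+\tfrac12[\eta,\eta]=-\tfrac12\partial\Omega(\theta,\theta).
  \]
  By Lemma~\ref{lem:descent}, $\omega+\rho(\eta)$ is a metric connection on $N$
  with torsion $\tau$.

  If $c=0$, then $\rho(\eta)=0$ and this is a $G$-connection. For the adjoint
  type with $\lie g\ne\so(3)$ we have $\dim\curv(\lie g)=1$, so $N$ is Einstein
  and locally symmetric. For the weak type, see~\cite[section 2]{MS}. In
  case~(b), choose an orthonormal basis $I_a$ of $\im\bF$ such that those with
  $a>r$ span $\ker\partial$. The second equation becomes
  $d\eta_a=-\ip{I_a\,\cdot}{\cdot}$ for $a\leqslant r$. Conversely, local
  primitives of the K\"ahler forms provide such an $\eta$.

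  If $c\neq0$, the equations say that $P$ is locally a torsion-free
  $Sp(m)Sp(1)$-structure on $N$ whose curvature has $\sP(1)$-component
  $-c\,\Omega$. This characterises the quaternionic K\"ahler manifolds of the
  stated scalar curvature~\cite[Chapter 14]{Besse}.
\end{proof}

\subsection{The Construction}

Let $D$ be a datum, and choose a block $(P_i,\kappa_i)$ for each $i$. On
$E=P_1\times\dots\times P_k\times L$ define the $\lie e$-valued form
\begin{equation}\label{eq:kappaE}
  \kappa_E=\ell^{-1}d\ell+\Ad(\ell^{-1})\sum_i\kappa_i,\qquad \ell\in L.
\end{equation}
Its components in $\lie g_i$, $W_i$ and $\lie l$ are
\[
  \omega_i,\qquad\rho_i(\ell)^{-1}\theta_i,\qquad
  \gamma=\ell^{-1}d\ell+\Ad(\ell^{-1})\sum\eta_i,
\]
where $\rho_i$ also denotes the homomorphism $L\to\bF_i^\times$. Put
$f_i=\log|\rho_i(\ell)|$.

Let $K\subset L$ be the connected subgroup with Lie algebra $\lie k$, and put
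$F=L/K$. If $K$ is not closed, this is understood as a local quotient. Let $A$
be the simply connected group of the abstract direct sum
$\lie a=\bigoplus\lie a_i$. It acts locally on $\prod S_i\times F$: an element
$q\in\lie a_i$ acts on $S_i$ as above, and on $F$ by left multiplication
by~$\exp(-tq)$.

\begin{proposition}\label{prop:construct}
  The local orbit space
  \[
    M(D;S_1,\dots,S_k)=(S_1\times\dots\times S_k\times F)/A
  \]
  carries a geometry whose torsion is parallel and equal to the torsion of
  $D$. With $g_i=|\theta_i|^2$ the metric of $N_i$, its metric is
  \begin{equation}\label{eq:metric}
    g=|\gamma_{\lie m}|^2+\sum_ie^{-2f_i}g_i ,
  \end{equation}
  and its connection form is $(\kappa_E)_{\lie h}+\beta\circ(\kappa_E)_V$.
\end{proposition}

\begin{proof}
  Put $\kappa_0=\sum\kappa_i$. By \eqref{eq:commute} and \eqref{eq:block},
  $d\kappa_0+\frac12[\kappa_0,\kappa_0]=\frac12\sum R_i(\theta_i,\theta_i)$.
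  The group $L$ acts by automorphisms of the bracket and fixes each
  $\lie g_i$. So the Maurer--Cartan equation gives
  \begin{equation}\label{eq:strE}
    \begin{aligned}
      d\kappa_E+\tfrac12[\kappa_E,\kappa_E]
      &=\Ad(\ell^{-1})\bigl(d\kappa_0+\tfrac12[\kappa_0,\kappa_0]\bigr)\\
      &=\tfrac12\sum R_i(\theta_i,\theta_i).
    \end{aligned}
  \end{equation}
  The $V$-component of this is \eqref{eq:first} for $(\kappa_E)_V$,
  $(\kappa_E)_{\lie h}$ and $T^\circ$. Adding $\beta\circ(\kappa_E)_V$ to the
  connection form replaces $T^\circ$ by $T$.

  The form $\kappa_E$ is pointwise surjective and vanishes on the generators
  of $\lie a$. These span its kernel, by a dimension count. Hence the leaves of
  $\ker(\kappa_E)_V$ are the local orbits of $A\times K\times\prod G_i$, and
  Lemma~\ref{lem:descent} applies.
\end{proof}

\begin{example}\label{ex:model}
  Every datum has \emph{model blocks}. As base $\bar N_i$ take flat space if
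  $\tau_i=0$ and $c_i=0$. For the weak type take $S^6=G_2/SU(3)$ or
  $S^7=Spin(7)/G_2$. If $c_i\ne0$ take quaternionic projective or hyperbolic
  space. In each case the function $R_i$ is a constant $\bar R_i$. If
  $\bar R_i\neq0$, then $\rho_i(L)$ is trivial or lies in $Sp(1)$, and so
  preserves $\bar R_i$. Thus all coefficients of \eqref{eq:strE} with respect
  to $\kappa_E$ are constant. The resulting geometry $\bar M(D)$ is therefore
  Ambrose--Singer.
\end{example}

\begin{example}\label{ex:examples}
  We give some data with $k=1$. A unitary summand with
  $\lie l=\lie a=\bR$ gives Sasakian manifolds. A symplectic summand with
  $\lie l=\sP(1)$, $\rho=\mathrm{id}$, $\partial=c\,\mathrm{id}$ and
  $\lie k=\un(1)$ gives twistor spaces.

  Next take $\lie k=0$ and $\lie l=\bR U\ltimes\lie a$, with $U$ a unit vector
  orthogonal to $\lie a$, $\ad U=-2$ on $\lie a$, $\rho(U)=-1$ and
  $\rho(\lie a)=0$. This gives
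  \begin{equation}\label{eq:cusp}
    g=dt^2+e^{2t}g_N+e^{4t}|\eta|^2 .
  \end{equation}
  For $\lie a=0$ these are warped products, as in~\cite{MP}.

  Finally, take $\lie l=\bH\ltimes\im\bH$ with the action in \eqref{eq:equiv},
  $\rho$ the projection to $\bH$, and $\partial$ the inclusion of the ideal.
  Each inner product on $\lie l$ gives a geometry with seven-dimensional fibre
  over any hyperK\"ahler manifold.
\end{example}

\section{Parallel Torsion}\label{sec:class}

\subsection{The Canonical Datum}

Let $M$ be simply connected with parallel torsion $T$, and let $B$, $\omega$,
$\theta$ and $\lie h$ be as in section~\ref{sec:frames}. Use
section~\ref{sec:berger} to decompose $V$ and $\lie h$, and put
$\lie l=\lie k\oplus\lie m$.

For unitary $i$, let $\mu_i(U)J_i$ be the imaginary part of
$T(U,\cdot)|_{W_i}$, where $U\in\lie m$. For adjoint $i$, let
$\phi_i(X)=\frac12T_i(X,\cdot)$, which lies in $\lie g_i$ by
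Lemma~\ref{lem:inv}. These define an equivariant map $\beta\colon V\to\lie h$
as before. We work with the connection $\omega^\circ=\omega-\beta\theta$ and
the parallelism $\kappa=\omega^\circ+\theta$. The torsion
$T^\circ=T-\delta\beta$ has two properties. First, $T^\circ(U,\cdot)$ is real
on each unitary $W_i$. Second, its component $\tau_i\colon\Lambda^2W_i\to W_i$
is non-zero exactly for the weak type.

\begin{proposition}\label{prop:datum}
  These objects extend to a datum $D(T)$ that depends only on $T$ and has
  torsion $T$. For the bracket of this datum,
  \begin{equation}\label{eq:strB}
    d\kappa+\tfrac12[\kappa,\kappa]=\tfrac12\sum_iR_i(\theta,\theta),
  \end{equation}
  where $R_i$ is a function from $B$ to $\Lambda^2W_i^*\otimes\lie g_i$.
\end{proposition}

\begin{proof}
  Fix $u\in B$. In this proof $[\cdot,\cdot]$ means $[\cdot,\cdot]_u$. By
  Lemma~\ref{lem:bianchi} and \eqref{eq:K}, apart from its components
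  $\Lambda^2W_i\to\lie g_i$, this bracket is $\lie h$-equivariant and depends
  only on $T$. Moreover, \eqref{eq:jacobi} gives the following principle.
  \begin{quote}
    $(*)$ Let each of $x,y,z$ lie in $\lie l$ or in one of the $W_j$. If two of
    them lie in the same $W_i$, the Jacobi identity for $x,y,z$ holds modulo
    $\lie g_i$. Otherwise it holds exactly.
  \end{quote}

  Let $\lie z$ be the centre of $\lie b$. It is spanned by the $J_i$ with $i$
  unitary. The $\lie b$-invariant part of $\lie e$ is $\lie l\oplus\lie z$.
  Equivariance under $\lie b$ gives $[\lie l,\lie b]=0$ and
  \begin{gather*}
    [\lie l,\lie l]\subset\lie l\oplus\lie z,\qquad [W_i,W_j]=0\quad(i\neq j),\\
    [W_i,W_i]\subset\lie g_i+W_i+\lie l+\lie z .
  \end{gather*}

  \emph{Step 1: the maps $\rho_i$.} For $x\in\lie l$, the map
  $\ad x\colon W_i\to\lie e$ is $\lie b$-equivariant. So it takes values in
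  $W_i$, except possibly for the adjoint type. In that case choose an
  isomorphism $\phi\colon W_i\to\lie g_i$, and note that $\phi(X)Y=-\phi(Y)X$.
  Then $[x,X]=\lambda X+\nu\phi(X)$ for some real $\lambda,\nu$. As $\tau_i=0$
  and $\bF_i=\bR$, we have $[W_i,W_i]\subset\lie g_i$. The $W_i$-component of
  $(*)$ for $x,X,Y$ is thus $2\nu\phi(X)Y=0$, so $\nu=0$.

  Hence in all cases $[x,X]=\rho_i(x)X$ for a linear map
  $\rho_i\colon\lie l\to\bF_i$, and $\re\rho_i(\lie k)=0$. For the unitary
  type, $\rho_i$ is real by Proposition~\ref{prop:types} and the choice
  of~$\mu_i$.

  \emph{Step 2: the Lie algebra $\lie l$.} For $x,y\in\lie l$, principle $(*)$
  shows that $[x,y]$ acts on $W_i$ as $[\rho_i(x),\rho_i(y)]$. When $i$ is
  unitary this commutator is zero. The imaginary part of the action of $[x,y]$
  is then its $J_i$-component, which must vanish. Thus
  $[\lie l,\lie l]\subset\lie l$. By $(*)$, $\lie l$ is a Lie algebra and each
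  $\rho_i$ is a homomorphism.

  \emph{Step 3: the maps $\partial_i$.} Let $X,Y\in W_i$ and $Z\in W_j$ with
  $j\ne i$. By $(*)$, $[[X,Y],Z]$ lies in $\lie g_i\cap W_j=0$. As in Step~2,
  it follows that $[X,Y]$ has no $J_j$-component. The $\lie l$-component of
  $[X,Y]$ is $\lie g_i$-invariant, so it factors through $\Omega_i$. Therefore
  \[
    [X,Y]\equiv\partial_i\Omega_i(X,Y)-\tau_i(X,Y)\pmod{\lie g_i},
    \qquad\rho_j\partial_i=0,
  \]
  for a linear map $\partial_i\colon\im\bF_i\to\lie l$. Now apply $(*)$ to
  $x\in\lie l$ and $X,Y\in W_i$. By \eqref{eq:Omega}, the $\lie l$-component is
  \eqref{eq:equiv}. The $W_i$-component says that $\rho_i(x)$ is a derivation
  of $\tau_i$. From here on we fix $i$ and omit it.

  \emph{Step 4: the weak type.} Here $\tau(aX,Y)=\bar a\,\tau(X,Y)$ for
  $a\in\bF$. So a derivation $a\in\bF$ satisfies $a=2\bar a$, whence $\rho=0$.
  For $\lie g_2$ we have $\im\bF=0$. For $\su(3)$, the $\lie l$-component of
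  $(*)$ for $X,Y,Z\in W$ is
  \[
    \cyc\,\ip{J\tau(X,Y)}Z\;\partial J=0 .
  \]
  Since $\ip{J\tau(\cdot,\cdot)}{\cdot}$ is a non-zero three-form,
  $\partial=0$.

  \emph{Step 5: the composition $\sigma=\rho\partial$ is imaginary.} Write
  $\re\sigma(q)=\ip vq$ with $v\in\im\bF$. Putting $x=\partial v$ and $q=v$ in
  \eqref{eq:equiv} gives $\partial(2|v|^2v+[\sigma(v),v])=0$. Apply $\re\rho$.
  As $[\sigma(v),v]$ is orthogonal to $v$, we find $2|v|^4=0$. So $\sigma$
  takes values in $\im\bF$. For the unitary type this means $\sigma=0$.

  \emph{Step 6: the symplectic type.} The $W$-component of $(*)$ for
  $X,Y,Z\in W$ says that
  \[
    X\wedge Y\longmapsto[X,Y]_{\lie g}+\sigma\Omega(X,Y)
  \]
  belongs to $\curv(\so(W))$. It is therefore a symmetric operator. Since
  $\sP(m)$ is orthogonal to $\im\bH$, and $\Omega$ is a multiple of the
  projection to $\im\bH$, we conclude that $\sigma$ is symmetric.

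  Choose a quaternionic triple $I_1,I_2,I_3$ with $\sigma I_a=s_aI_a$. Applying
  $\rho$ to \eqref{eq:equiv} with $x=\partial p$ gives
  $[\sigma p,\sigma q]=\sigma[\sigma p,q]$. Hence $s_as_b=s_as_d$ whenever
  $a,b,d$ are distinct. Either all the eigenvalues are equal, which is
  \eqref{eq:cross}, or after renumbering $s_1\ne0=s_2=s_3$.

  Suppose the latter. For $a=2,3$, equation \eqref{eq:equiv} gives
  \[
    s_1\partial[I_1,I_a]=[\partial I_1,\partial I_a]
    =-[\partial I_a,\partial I_1]=0 .
  \]
  So $\ker\partial$ is spanned by $I_2$ and $I_3$. By \eqref{eq:equiv},
  commutation with $\rho(\lie l)$ preserves this kernel, which forces
  $\rho(\lie l)\subset\bR+\bR I_1$. The components \eqref{eq:components} of $T$
  agree with those of $T^\circ$ for the symplectic type. They are therefore
  preserved by the algebra $\un(2m)$ defined by $I_1$. This gives
  $\un(2m)\subset\lie g=\sP(m)$, a contradiction.

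  We have now verified Definition~\ref{def:datum}, and shown that
  $[\cdot,\cdot]_u$ agrees with the bracket of the datum up to terms
  $\Lambda^2W_i\to\lie g_i$. This is \eqref{eq:strB}. The torsion of the datum
  is $T^\circ+\delta\beta=T$.
\end{proof}

We call $D(T)$ the \emph{canonical datum} of $T$.

\subsection{Commuting Flows}

Fix $u_0\in B$. By \eqref{eq:strB}, the fields $\hat x$ with $x\in\lie p_i$
span an integrable distribution. Let $P_i$ be its leaf through $u_0$, and let
$\kappa_i$ be the restriction of $\kappa$ to $P_i$. The compact group $G_i$
acts freely on $P_i$, and \eqref{eq:strB} restricts to \eqref{eq:block}. So
$S_i=P_i/G_i$ is a block. We call these the \emph{blocks of $M$ at~$u_0$}.

\begin{lemma}\label{lem:flows}
  There is a smooth map $\Psi$ from a neighbourhood of $(u_0,\dots,u_0,1)$ in
  $E=\prod P_i\times L$ to $B$ that takes this point to $u_0$ and satisfies
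  $\Psi^*\kappa=\kappa_E$. If $M$ is complete, then the blocks are complete and
  $\Psi$ is defined on all of $E$.
\end{lemma}

\begin{proof}
  Suppose first that $M$ is complete. As $H$ is compact, the metric
  $|\kappa|^2$ on $B$ is complete. The fields $\hat x$ have constant length, so
  they are complete. The leaves $P_i$, and hence the $S_i$, are complete too.

  Let $\Gamma_i$ be the group generated by the flows of the $\hat x$ with
  $x\in\lie p_i$, so that $P_i=\Gamma_iu_0$. By \eqref{eq:strB} and
  \eqref{eq:commute}, the fields from $\lie p_i$ commute with those from
  $\lie p_j$ for $j\neq i$. Hence $\Gamma_i$ commutes with $\Gamma_j$. Define
  \[
    \Phi\colon\prod P_i\to B,\qquad
    \Phi(h_1u_0,\dots,h_ku_0)=h_1\cdots h_ku_0\qquad(h_i\in\Gamma_i).
  \]
  This is well defined: any one $h_i$ may be moved to the right of the others,
  so the product depends on $h_i$ only through $h_iu_0$. The time-one flows of
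  the $\hat x$, for small $x\in\lie p_i$, give charts around each point of
  $P_i$, and $\Phi$ is smooth in these charts. As a function of its $i$th
  argument, $\Phi$ is the restriction of the diffeomorphism
  $\prod_{j\ne i}h_j$, which preserves $\hat x$ for all $x\in\lie p_i$. Thus
  $\Phi^*\kappa=\sum\kappa_i$.

  The fields $\hat x$ with $x\in\lie l$ form a Lie algebra of complete vector
  fields. By Palais' theorem~\cite{Palais} they integrate to a right action of
  $L$. Equation \eqref{eq:strB} gives
  $\mathcal L_{\hat x}\kappa=-\ad x\circ\kappa$, so $\ell\in L$ pulls $\kappa$
  back to $\Ad(\ell^{-1})\kappa$. Therefore $\Psi(p,\ell)=\Phi(p)\cdot\ell$
  pulls $\kappa$ back to \eqref{eq:kappaE}.

  Without completeness, use the same formulae with each $h_i$ the time-one flow
  of a small element of $\lie p_i$, and with the local action of $L$.
\end{proof}

\subsection{Classification}

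A \emph{framed} geometry is one with a chosen adapted frame. A \emph{pointed}
block is one with a chosen point of $P_i$. Isomorphisms of blocks are required
to preserve $\kappa_i$.

\begin{theorem}\label{thm:local}
  Let $V$ be a Euclidean vector space and $T\in\Lambda^2V^*\otimes V$. The
  following are equivalent:
  \begin{enumerate}[\upshape (a)]
  \item some geometry has parallel torsion $T$;
  \item $T$ is the torsion of a datum;
  \item some Ambrose--Singer geometry has torsion $T$.
  \end{enumerate}
  When these hold, the geometries with parallel torsion $T$ are locally exactly
  the spaces
  \[
    M(D(T);S_1,\dots,S_k),
  \]
  where the $S_i$ are arbitrary blocks for $D(T)$. This construction is a
  bijection from isomorphism classes of $k$-tuples of germs of pointed blocks
  to isomorphism classes of germs of framed geometries with parallel
  torsion~$T$.
\end{theorem}

\begin{proof}
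  Proposition~\ref{prop:datum} shows that (a) implies (b), and
  Example~\ref{ex:model} that (b) implies (c). Clearly (c) implies (a).

  Any choice of blocks gives a geometry with parallel torsion $T$, by
  Proposition~\ref{prop:construct}. Conversely, let $M$ be such a geometry.
  Restrict to a simply connected open set and take the blocks at $u_0$. The map
  $\Psi$ of Lemma~\ref{lem:flows} is a submersion, since $\kappa_E$ is
  surjective. Its composition with $B\to M$ has kernel $\ker(\kappa_E)_V$.
  Also, $\Psi$ pulls $\theta$ and $\omega=\omega^\circ+\beta\theta$ back to the
  forms of Proposition~\ref{prop:construct}. So it induces a local isomorphism
  of framed geometries $M(D(T);S_1,\dots,S_k)\to M$.

  It remains to recover the blocks. An isomorphism of framed geometries lifts
  to the bundles $B$, where it preserves $\kappa$ and $u_0$. It therefore
  induces isomorphisms of the pointed blocks. Finally, start with pointed
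  blocks $(P_i,p_i)$ and perform the construction. Lemma~\ref{lem:descent}
  provides a local map $E\to B$ that pulls $\kappa$ back to $\kappa_E$. On the
  copy of $P_i$ through $(p_1,\dots,p_k,1)$ it pulls $\kappa$ back to
  $\kappa_i$. So it identifies $P_i$ locally with the corresponding leaf
  in~$B$.
\end{proof}

\begin{remark}
  Suppose that $T\neq0$ and the holonomy algebra is irreducible. Then $\lie h$
  is irreducible. Either $k=0$ and $M$ is Ambrose--Singer, or $V=W_1$ is of
  adjoint or weak type. This is the alternative found in \cite[Theorem
  5.14]{CS} and \cite[Theorem 4.4]{MS}.
\end{remark}

The bases $N_i$ need not exist globally, as irregular Sasakian manifolds show.
The blocks, on the other hand, do.

\begin{theorem}\label{thm:global}
  Let $M$ be a complete, simply connected geometry with parallel torsion $T$.
  For the canonical datum $D(T)$, the subgroup $K$ is closed in $L$, and there
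  are complete blocks $S_i$ and an isomorphism of geometries
  \[
    M\cong(S_1\times\dots\times S_k\times L/K)/A .
  \]
  The quotient map is a fibre bundle.

  Conversely, take any datum with $K$ closed, and any complete blocks. If the
  orbit space is a manifold and the quotient map is a submersion, then the
  resulting geometry is complete.
\end{theorem}

\begin{proof}
  We first consider any datum with $K$ closed and any complete blocks. The
  group $A$ then acts globally on $Q=\prod S_i\times F$, by Palais' theorem.
  The functions $f_i$ descend to $F$. Let $g_F$ be the homogeneous metric on
  $F$, and put
  \[
    \tilde g=g_F+\sum_ie^{-2f_i}\bigl(|\theta_i|^2+|\eta_i|^2\bigr).
  \]
  This metric on $Q$ is complete. Indeed, a curve of finite length projects
  into a compact subset of $F$, where the $f_i$ are bounded, so its projections
  to the $S_i$ have finite length as well.

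  The distribution $\mathcal D=\bigoplus\ker\eta_i\oplus TF$ is complementary
  to the orbits of $A$, and on it $\tilde g$ agrees with \eqref{eq:metric}. Let
  $\psi\colon Q\to M'$ be a submersion to a connected Riemannian manifold that
  pulls the metric back to \eqref{eq:metric}. Lifting curves along $\mathcal D$
  preserves length, so by completeness every path lifts in full. Hence $\psi$
  is a surjective fibre bundle, by Ehresmann's argument. Moreover, a curve of
  finite length defined on $[0,1)$ has a lift that converges, so $M'$ is
  complete. This proves the converse statement.

  Now let $M$ be complete and simply connected. Lemma~\ref{lem:flows} provides
  complete blocks and a map $\Psi\colon E\to B$. The map $L\to M$ that sends
  $\ell$ to the base point of $u_0\cdot\ell$ has constant rank, and its kernel
  is the left-invariant distribution defined by $\lie k$. So $K$ is a connected
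  component of a fibre of this map, and is closed.

  The composition of $\Psi$ with $B\to M$ descends to a submersion
  $\psi\colon Q\to M$ that pulls $g$ back to \eqref{eq:metric}. The connected
  components of its fibres are the orbits of $A$. We have just seen that $\psi$
  is a fibre bundle. Since $Q$ is connected and $M$ is simply connected, the
  fibres are connected. Hence $M=Q/A$, and the connections agree as in
  Theorem~\ref{thm:local}.
\end{proof}

\section{Skew Torsion and Einstein Metrics}\label{sec:last}

\subsection{Skew-symmetric Torsion}

By \eqref{eq:torsion}, the torsion of a datum is a three-form if and only if
$\lie l=\lie k\oplus\lie m$ is naturally reductive and, for all $i$, all
$U\in\lie m$ and all $q\in\im\bF_i$,
\begin{equation}\label{eq:skew}
  \re\rho_i=0,\qquad
  \ip{\rho_i(U)-\mu_i(U)J_i}q=\ip{(\partial_iq)_{\lie m}}U .
\end{equation}

\begin{theorem}\label{thm:skew}
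  A complete, simply connected geometry with parallel skew-symmetric torsion is
  a product of geometries of the following kinds:
  \begin{enumerate}[\upshape (a)]
  \item a Riemannian manifold with its Levi-Civita connection;
  \item a three-manifold with a constant multiple of its volume form;
  \item a flat compact simple Lie algebra $\lie g$, or a symmetric space
    $(G\times G)/G$ or $G^{\bC}/G$ with $G$ simple, with a multiple of the
    canonical three-form;
  \item a strictly nearly K\"ahler six-manifold or a nearly parallel $G_2$
    manifold;
  \item a space $(S_1\times\dots\times S_r\times L/K)/A$ with $r\geqslant0$,
    where $L/K$ is naturally reductive, each $S_i$ is Sasakian or
    $3$-$(\alpha,\delta)$-Sasakian, and the datum satisfies~\eqref{eq:skew}.
  \end{enumerate}
  Without the global hypotheses the same holds locally. Conversely, all these
  geometries have parallel skew-symmetric torsion.
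\end{theorem}

\begin{proof}
  Use the canonical datum. Let $i$ be symplectic, and put $Z=\ker\partial_i$.
  We claim that $Z=0$. By \eqref{eq:skew}, $\rho_i(\lie m)$ is orthogonal to
  $Z$. By \eqref{eq:equiv}, commutation with $\rho_i(\lie m)$ preserves $Z$. If
  $\dim Z$ is $1$ or $3$, these facts force $\rho_i(\lie m)=0$, and then by
  \eqref{eq:skew} no component of $T$ involves $W_i$. If $\dim Z=2$, the
  components that involve $W_i$ use only a complex structure spanning
  $Z^\perp$. In either case $T$ is preserved by some
  $\un(2m)\leqslant\so(W_i)$, which contradicts $\lie g_i=\sP(m)$.

  So every block with $\lie a_i\ne0$ is Sasakian or
  $3$-$(\alpha,\delta)$-Sasakian. A block with $\lie a_i=0$ is not symplectic,
  so $\rho_i$ is real, and \eqref{eq:skew} gives $\rho_i=0$ and $\mu_i=0$. By
  \eqref{eq:kappaE}, such a block is a direct factor of the geometry, and it is
  of one of the kinds (a)--(d). The result now follows from
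  Theorems~\ref{thm:local} and~\ref{thm:global}.
\end{proof}

By \cite[Corollary 6.3]{CS}, invariant skew-symmetric intrinsic torsion is
parallel as soon as the structure group fixes no non-zero tangent vector.
Theorem~\ref{thm:skew} therefore also extends the classification of such
$G$-structures in \cite[section 6]{CS} beyond the irreducible case.

\subsection{Einstein Metrics}

Let $D$ be a datum, and let $\epsilon_i$ be the Einstein constant of the model
base $\bar N_i$ of Example~\ref{ex:model}. The Ricci tensor of the Riemannian
metric of $\bar M(D)$ is an $\lie h$-invariant symmetric form $\bar r$ on $V$,
determined algebraically by $D$. By Schur's Lemma, it is the sum of a form
$\bar r_{\lie m}$ on $\lie m$ and of multiples $s_i\ip\cdot\cdot$ of the inner
products on the~$W_i$.

\begin{theorem}\label{thm:einstein}
  The metric of $M(D;S_1,\dots,S_k)$ satisfies $\Ric=\Lambda g$, with $\Lambda$
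  constant, if and only if
  \begin{enumerate}[\upshape (a)]
  \item $\bar r_{\lie m}=\Lambda\ip\cdot\cdot$;
  \item $s_i=\Lambda$ for each $i$ with $\re\rho_i\ne0$;
  \item $\Ric^{N_i}=(\epsilon_i+\Lambda-s_i)g_i$ for each $i$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  For a metric connection with parallel torsion, the Riemannian curvature
  differs from the curvature of the connection by a universal quadratic
  expression in the torsion~\cite[section 2]{CS}. Apply this to the connection
  $(\kappa_E)_{\lie h}$. By \eqref{eq:strE}, in the frames given by $\kappa_E$
  the Riemannian curvatures of $M$ and $\bar M(D)$ differ by
  $\frac12\sum(R_i-\bar R_i)(\theta_i,\theta_i)$. In the same way,
  $R_i-\bar R_i$ is the difference of the Riemannian curvatures of $N_i$ and
  $\bar N_i$. Its values commute with $\rho_i(\ell)$, so its Ricci contraction
  is unaffected by the passage from $\theta_i$ to
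  $\rho_i(\ell)^{-1}\theta_i$. Hence
  \[
    \Ric=\bar r_{\lie m}(\gamma_{\lie m},\gamma_{\lie m})
    +\sum_i\bigl(s_ie^{-2f_i}g_i+\Ric^{N_i}-\epsilon_ig_i\bigr).
  \]
  Comparing with \eqref{eq:metric}, we see that $\Ric=\Lambda g$ is equivalent
  to (a) together with
  \[
    \Ric^{N_i}=\bigl(\epsilon_i+(\Lambda-s_i)e^{-2f_i}\bigr)g_i
    \qquad\text{for all }i.
  \]
  The left-hand side does not depend on $\ell$. The function $f_i$ is zero if
  $\re\rho_i=0$, and is nowhere locally constant otherwise. This gives (b)
  and~(c).
\end{proof}

For example, if $N$ is flat and $|\eta|^2$ is suitably normalised, then
\eqref{eq:cusp} is a hyperbolic or Damek--Ricci space. So it remains Einstein
for every Ricci-flat $N$ of the appropriate type; compare the metrics of
Fowdar~\cite{Fowdar}. In fact, every Einstein metric with parallel torsion is
obtained from a locally homogeneous one by a substitution of this kind.

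\begin{corollary}
  Let $M$ be a geometry with parallel torsion $T$ and $\Ric=\Lambda g$. Then
  there is an Ambrose--Singer geometry with torsion $T$ and $\Ric=\Lambda g$,
  from which $M$ is obtained locally by replacing the base of each block by an
  Einstein manifold of the same type and Einstein constant.
\end{corollary}

\begin{proof}
  Take $D=D(T)$. If $s_i=\Lambda$, use the model block. If $s_i\ne\Lambda$,
  then by Theorem~\ref{thm:einstein}(c) the tensor
  $R_i-\bar R_i\in\curv(\lie g_i)$ is not Ricci-flat. So the type is
  orthogonal, unitary or adjoint, and (b) gives $\rho_i=0$. In this case use as
  base a real space form, a complex space form, or one of $(G\times G)/G$ and
  $G^{\bC}/G$, with the Einstein constant of $N_i$. The coefficients of
  \eqref{eq:strE} are then constant, so the geometry is Ambrose--Singer. It has
  $\Ric=\Lambda g$ by Theorem~\ref{thm:einstein}.
\end{proof}

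\end{document}
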